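\documentclass[a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}

\def\cB{\mathcal{B}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\cX{\mathcal{X}}
\def\bA{{\mathbb A}}
\def\bG{{\mathbb G}}
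\def\bP{{\mathbb P}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\oK{\overline{K}}
\def\oR{\overline{R}}
\def\ST{\overline{\mathrm{ST}}}

\begin{document}
\title[Langton's theorem for stacks]{Semistable reduction for algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Langton's semistable reduction theorem holds for every line bundle on every algebraic stack of finite type, in any characteristic, if stability is tested on all isotrivial degenerations. We deduce that $\Theta$-reductivity can be dropped from the criterion for proper good moduli spaces. We also show that semistable torsors under parahoric group schemes on curves have projective moduli spaces in every characteristic, wild ramification included.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this article is to show that semistable reduction is a general property of algebraic stacks, which needs neither Harder-Narasimhan filtrations nor reductive groups.

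Let $\cL$ be a line bundle on a stack $\cX$. A \emph{degeneration} of a geometric point $x\in\cX(k)$ is a point of $\cX(k[[s]])$ together with an isomorphism of its generic fiber with the constant family $x$. A basis of $\cL_x$ then defines a rational section of $\cL$ over $k[[s]]$. We call $x$ \emph{semistable} if this section never has a pole.

\begin{theorem}\label{main}
Let $\cX$ be an algebraic stack of finite type over a noetherian ring and let $\cL$ be a line bundle on $\cX$.

Let $R$ be a complete discrete valuation ring with algebraically closed residue field, and let $\xi\in\cX(R)$ have semistable generic fiber. Then there exist a finite extension $R'$ of $R$ and a point $\xi'\in\cX(R')$ which has the same generic fiber as $\xi_{R'}$ and whose special fiber is semistable.

The same holds if $\cX$ is only locally of finite type and satisfies:
\begin{itemize}
\item[(B)] Every quasi-compact subset of $\cX$ lies in a quasi-compact open substack $\cU$ such that all points of $\cU$ which are unstable in $\cX$ are unstable in $\cU$.
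\end{itemize}
\end{theorem}

The ring $R$ may have mixed characteristic, the automorphism groups are arbitrary, and no positivity is asked of $\cL$.

For sheaves, semistable reduction is due to Langton \cite{Langton}. For principal bundles on curves it was obtained by Faltings \cite{Faltings} and Balaji--Seshadri \cite{BS1} in characteristic $0$, and by Balaji--Parameswaran \cite{BP} in large characteristic. Heinloth \cite{H1} reached small characteristics by adapting Langton's algorithm, and his paper is our starting point. Alper, Halpern-Leistner and Heinloth \cite{AHH} later extended the algorithm to stacks equipped with a $\Theta$-stratification, that is, with a theory of Harder-Narasimhan filtrations. Theorem \ref{main} requires no such structure.

The Hilbert-Mumford criterion for stacks \cite{HL,H3} only tests degenerations which are $\bG_m$-equivariant. It gives the same semistable points if $\cL$ is \emph{convex} (Definition \ref{convex}), a condition modelled on Halpern-Leistner's strict $S$-monotonicity. In that case we also get moduli spaces.

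\begin{theorem}\label{moduli}
Let $\cX$ be locally of finite type over an algebraically closed field $k$, with affine diagonal, and assume that $\cX$ satisfies the existence part of the valuative criterion for properness. Let $\cL$ be a convex line bundle satisfying {\rm (B)}.

Then the semistable points are those given by the Hilbert-Mumford criterion, and they form an open substack $\cX^{ss}$. If $\cX^{ss}$ is quasi-compact and $k$ has characteristic $0$, then $\cX^{ss}$ has a proper good moduli space.

In particular, in characteristic $0$ a stack of finite type with affine diagonal has a proper good moduli space if and only if it is $S$-complete and satisfies the existence part of the valuative criterion.
\end{theorem}

The criterion of \cite[Theorem A]{AHH} has a third condition, $\Theta$-reductivity. In the proper case it is thus a consequence of the other two.

Finally we return to bundles on curves, and allow any semisimple group over the function field.

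\begin{theorem}\label{parahoric}
Let $C$ be a smooth projective connected curve over an algebraically closed field $k$ of any characteristic. Let $\cG$ be a parahoric group scheme over $C$ with semisimple generic fiber. Let $\cG\subset\SL(\cV)$ be a faithful representation with quasi-affine quotient, and let $\cL$ be the inverse of its determinant of cohomology on $\Bun_\cG$.

Then semistability is given by Ramanathan's inequalities {\rm (\ref{ramanathan})}, and $\Bun_\cG^{ss}$ has a projective adequate moduli space. This space is $\Proj$ of the finitely generated ring $k\oplus\bigoplus_{j>0}H^0(\Bun_\cG,\cL^j)$.
\end{theorem}

For constant groups, projective moduli spaces come from the work of G\'omez, Langer, Schmitt and Sols \cite{GLSS} together with \cite{H1}. Balaji and Seshadri \cite{BS2} treated generically split parahoric groups over the complex numbers. Proper moduli spaces for more general parahoric groups were constructed in \cite{H3} when all semistable torsors are stable, and in \cite{AHH} in characteristic $0$. Here $\cG$ may be wildly ramified and the characteristic may be $2$.

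The argument has four steps.
\begin{enumerate}
\item Each extension of the generic fiber defines a lattice in the generic fiber of $\cL$, and hence a rational number, its height. On a chart of $\cX$ the height is the valuation of a function $u$. Semistability of the generic fiber says that $u$ is integral over the chart. So the maximum principle of rigid geometry gives an extension of minimal height.
\item Any degeneration of the special fiber can be transplanted to $R[\pi^{1/N}]$ for large $N$, by Newton's method. A destabilizing one lowers the height. This proves Theorem \ref{main}.
\item If $\cL$ is convex, extensions of minimal height are unique up to an elementary modification. This leads to Theorem \ref{moduli}.
\item For $\cG$-torsors, stability is governed by finitely many polyhedral cones. This gives condition (B) and a quasi-projective moduli space, which is then proper by Theorem \ref{main}.
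\end{enumerate}

The algorithms of \cite{Langton,H1,AHH} improve the special fiber step by step, and must choose the canonical destabilizing direction each time in order to terminate. We find the last step directly, so any destabilizing direction will do. Behrend's conjecture, which caused the restrictions on the characteristic in \cite{H1}, therefore never appears.

Several ideas are borrowed. Testing stability on arcs was proposed by Donaldson \cite{Don} for K-stability and developed by Dervan and Reboulet \cite{DR}. That semistable models minimize a height is known in geometric invariant theory \cite{Burnol,Kollar,WX}, and a minimization over models is used for Fano varieties in \cite{BLXZ}. Our second step generalizes the conjugation of cocycles in \cite{H1}. The parameter space in the fourth step is a variant of those in \cite{GLSS,Schmitt}.

\begin{notation}
All stacks are quasi-separated and locally of finite type over a noetherian ring $\Lambda$. By $R$ we always mean a complete discrete valuation ring over $\Lambda$ with algebraically closed residue field $k$, fraction field $K$ and uniformizer $\pi$. The valuation $v$ of $\oK$ is normalized by $v(\pi)=1$, and $\oR$ is its valuation ring. A point over a field is called semistable if it is so over the algebraic closure. We write $\Theta=[\bA^1/\bG_m]$.
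\end{notation}

\begin{remark}
Theorem \ref{main} has content even for linear actions. Let $H$ be any flat affine group scheme of finite type over $R$, acting linearly on $R^n$, and take $\cO(1)$ on $[\bP^{n-1}/H]$. A vector is semistable if and only if the closure of its orbit misses $0$. So every such vector over $K$ can be moved by $H(\oK)$ and rescaled so that its reduction has the same property. For reductive $H$ one proves this with invariant polynomials. In general there are not enough of them.
\end{remark}

\section{Stability of points of a stack}

Fix $x\in\cX(K)$ and a basis $e$ of the line $x^*\cL$.

\begin{definition}
A \emph{model} of $x$ is a point $\xi\in\cX(R')$ over a finite extension $R'$ of $R$, together with an isomorphism $\xi_{K'}\cong x_{K'}$. Its \emph{height} is $h(\xi)=v(u)$, where $u\in K'$ is such that $u^{-1}e$ generates $\xi^*\cL$.
\end{definition}

A degeneration of $x\in\cX(k)$ is thus a model of the constant point $x_{k((s))}$. Its \emph{weight} is its height for a constant basis $e$, and its \emph{limit} is its special fiber. So $x$ is semistable if and only if all weights are $\geq0$, that is, if the constant model has minimal height. This holds in particular if some section of a positive power of $\cL$ does not vanish at $x$.

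A \emph{filtration} of $x$ is a map $\Theta_k\to\cX$ sending $1$ to $x$. It defines a degeneration. The Hilbert-Mumford criterion asks that all filtrations have weight $\geq 0$.

\begin{remark}
For arbitrary stacks this criterion is strictly weaker, and we do not assert Theorem \ref{main} for it. Nor is the semistable locus always open. For $\cO(-1)$ on $[\bP^1/\bG_a]$ all filtrations are trivial, the open point is unstable, and the closed point is semistable.
\end{remark}

Assume now that $\cX$ is of finite type. Choose a smooth surjection $Q\to\cX$ from an affine scheme, a trivialization of $\cL$ on $Q$, and generators $f_1,\dots,f_n$ of the $\Lambda$-algebra $\cO(Q)$. For a point $x$ over any field $K$, choose an \'etale surjection
$$W\to \Spec K\times_\cX Q$$
from an affine scheme. On $W$ the line bundle has two trivializations, $e$ and the one from $Q$. Their quotient is a unit $u\in\cO(W)^*$. Let $q:W\to Q_K$ be the projection, and let
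$$Y\subset Q_K\times\bP^1$$
be the closure of the image of $(q,u)$.

\begin{lemma}\label{criterion}
A point $y\in Q(\oK)$ lies over the limit of a degeneration of $x$ of negative weight if and only if $(y,\infty)\in Y$. In particular, $x$ is semistable if and only if $Y$ does not meet $Q_K\times\{\infty\}$. The semistable points form a constructible subset of $\cX$.
\end{lemma}
\begin{proof}
By smoothness, a degeneration lifts to a point of $Q(\oK[[s]])$ passing through any given lift $y$ of its limit. After a finite extension of $\oK((s))$ its generic point lifts to $W$, and the order of $u$ is a positive multiple of the weight. If this is negative, then $(y,\infty)\in Y$. Conversely, the image of $W$ is constructible, so every point of $Y(\oK)$ is the limit of a $\oK((s))$-point of $W$. Such a point defines a degeneration, of negative weight if $u$ tends to $\infty$.

For the last claim, perform the construction for the family $Q\to\cX$ in place of $x$. The fiberwise closure of a constructible set is constructible, by noetherian induction. We conclude by Chevalley's theorem.
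\end{proof}

The same argument shows that every $\oK$-point in the closure of $x$ in $\cX_{\oK}$ is the limit of a degeneration. We also see that semistability is unchanged by extension of the field.

\section{First step: Find a model of minimal height}

\begin{proposition}\label{minimal}
Let $\cX$ be of finite type and $x\in\cX(K)$.
\begin{enumerate}
\item If $x$ is semistable and has a model, then it has a model of minimal height.
\item If $x$ has a degeneration of negative weight whose limit has a model, then the heights of the models of $x$ are not bounded below.
\end{enumerate}
\end{proposition}
\begin{proof}
A point $w\in W(\oK)$ with $q(w)\in Q(\oR)$ defines a model of height $v(u(w))$. All heights arise in this way, since the finite extensions of $R$ are strictly henselian and $Q\to\cX$ is smooth and surjective.

The image of $W(\oK)$ contains a Zariski dense open subset of $Y(\oK)$. As $\oK$ is algebraically closed, this image is therefore dense for the topology defined by $v$. The subset $Q(\oR)\subset Q(\oK)$, given by $v(f_i)\geq0$, is open for this topology.

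(1) By Lemma \ref{criterion} we have $Y\subset Q_K\times\bA^1$. So $Y$ is both proper and affine over $Q_K$, hence finite. The locus in $Y$ where all $v(f_i)\geq0$ is therefore an affinoid. The function $u$ does not vanish identically on it, because $x$ has a model. By the maximum principle \cite[6.2.1]{BGR}, $v(u)$ attains its infimum at a $\oK$-point of this affinoid. The set of such points is open, so it meets the image of $W(\oK)$.

(2) The limit has a lift $y\in Q(\oR)$, and $(y,\infty)\in Y$ by Lemma \ref{criterion}. Points of $W(\oK)$ whose images tend to $(y,\infty)$ give models whose heights tend to $-\infty$.
\end{proof}

\section{Second step: Lower the height if the special fiber is unstable}

\begin{proposition}\label{transplant}
Let $\xi\in\cX(R)$ be a model of $x$. Suppose its special fiber has a degeneration of weight $\mu$ with limit $y$. Then $x$ has a model with special fiber $y$ and height $h(\xi)+\epsilon\mu$, for some rational $\epsilon>0$.
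\end{proposition}
\begin{proof}
We may assume that $\cX$ is of finite type and that $e$ generates $\xi^*\cL$. This time let $W\to\Spec R\times_\cX Q$ be an \'etale surjection. Then $W$ is smooth over $R$ and carries the functions $f_i$ and $u$. After a finite extension of $k((s))$, which multiplies $\mu$ by a positive integer, the degeneration lifts to a point $\gamma\in W(k((s)))$ with
$$f_i(\gamma)\in k[[s]],\qquad \ord_s u(\gamma)=\mu.$$
By the local structure of smooth morphisms, we can shrink $W$ around $\gamma$ so that
$$W=\Spec R[z_0,\dots,z_d][1/g]/(P),$$
with $\partial P/\partial z_0$ invertible on $W$. Let $\gamma_0,\dots,\gamma_d$ be the coordinates of $\gamma$.

Put $R_N=R[s]/(s^N-\pi)$, with fraction field $K_N$. Note that $R_N/\pi=k[s]/(s^N)$, also in mixed characteristic. Let $\alpha=(\alpha_N)$ be a sequence of elements $\alpha_N\in K_N$, defined for large $N$, and let $\beta\in k((s))$. We write $\alpha\approx\beta$ if there is a $c$, independent of $N$, such that $s^c\alpha_N$ and $s^c\beta$ are integral and have the same image in $k[s]/(s^{N-c})$. This relation is compatible with sums and products, and with inverses if $\beta\neq0$. Every element of $R$ is related to its residue class.

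Choose sequences $\alpha_j\approx\gamma_j$. Then $P(\alpha)\approx0$, so the $s$-order of $P(\alpha)$ is at least $N$ minus a constant. The $s$-order of $(\partial P/\partial z_0)(\alpha)$ is bounded. By Newton's lemma we can therefore change $\alpha_0$ for large $N$ so that $P(\alpha)=0$, while keeping $\alpha_0\approx\gamma_0$. Since $g(\alpha)\approx g(\gamma)\neq 0$, we obtain points of $W(K_N)$ with
$$f_i(\alpha)\approx f_i(\gamma),\qquad u(\alpha)\approx u(\gamma).$$
For large $N$ it follows that the $f_i(\alpha)$ lie in $R_N$ and have the same residue classes as the $f_i(\gamma)$, and that $v(u(\alpha))=\mu/N$. This is the required model.
\end{proof}

\begin{corollary}\label{minss}
A model of minimal height has semistable special fiber. In particular, the limit of a degeneration of weight $0$ of a semistable point is semistable.\qed
\end{corollary}

\begin{proof}[Proof of Theorem \ref{main}]
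If $\cX$ is of finite type, combine Proposition \ref{minimal}(1) and Corollary \ref{minss}. In general, choose $\cU$ as in (B) containing the image of $\xi$. The generic fiber is semistable in $\cU$. So it has a model whose special fiber is semistable in $\cU$, and hence in $\cX$.
\end{proof}

\begin{remark}
For stability conditions of Gieseker type one takes several line bundles $\cL_1,\dots,\cL_r$ and orders the weights lexicographically. The theorem remains true. In the first step, once the minimal height $v(c_1)$ for $\cL_1$ is found, add $c_1/u_1$ to the list of the $f_i$. By semistability $u_2$ has no pole on an arc in $W$ along which all these functions are regular. So the same argument minimizes the second height, and so on. The second step treats all $u_j$ at once.
\end{remark}

\section{Third step: Construct proper moduli spaces}

In this section $\Lambda$ is an algebraically closed field and $\cX$ has affine diagonal. Following \cite{AHH}, put
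$$\ST_R=[\Spec (R[a,b]/(ab-\pi))/\bG_m],$$
where $a$ and $b$ have weights $1$ and $-1$. The complement of its closed point $0$ consists of two copies of $\Spec R$, glued along $\Spec K$. Two models $\xi,\xi'$ of the same point therefore define a map $\ST_R-0\to\cX$. They differ by an \emph{elementary modification} if this map extends to $\ST_R$.

The stack $\cX$ is \emph{$S$-complete} if all maps $\ST_R-0\to\cX$ extend to $\ST_R$, and \emph{$\Theta$-reductive} if all maps $\Theta_R-0\to\cX$ extend to $\Theta_R$. Both conditions can be tested on rings $R$ as in our notation, and after extending $R$ \cite[\S3]{AHH}.

For an elementary modification, the locus $b=0$ is a filtration of the special fiber of $\xi$. Let $\mu$ be its weight. Then
\begin{equation}\label{elementary}
h(\xi')-h(\xi)=\mu\cdot v(\pi).
\end{equation}
Indeed, let $g$ be a homogeneous generator of $\cL$ over $R[a,b]/(ab-\pi)$. The invariant generators on $a\neq0$ and on $b\neq0$ are $a^\mu g$ and $b^{-\mu}g$, and their quotient is $\pi^\mu$.

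\begin{definition}\label{convex}
The line bundle $\cL$ is \emph{convex} if any two models of the same point can be joined, after a finite extension, by a chain $\xi_0,\dots,\xi_r$ of elementary modifications such that $h(\xi_{i-1})\leq h(\xi_i)$ implies $h(\xi_i)<h(\xi_{i+1})$ for $0<i<r$.
\end{definition}

For example, the trivial line bundle is convex if and only if $\cX$ is $S$-complete.

\begin{proposition}\label{open}
Under the assumptions of Theorem \ref{moduli}, semistability is given by the Hilbert-Mumford criterion. The semistable locus is open and $S$-complete, and it satisfies the existence part of the valuative criterion.
\end{proposition}
\begin{proof}
Let $\xi$ be a model whose special fiber satisfies the Hilbert-Mumford criterion. In a chain as in Definition \ref{convex} starting at $\xi$, the first step does not lower the height, by (\ref{elementary}). Hence all later steps raise it. So $\xi$ has minimal height. Applied to constant models, this proves the first claim.

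Since $\xi$ has minimal height, its generic fiber is semistable. Otherwise we could apply Proposition \ref{minimal}(2) to a sufficiently large quasi-compact open substack. So the semistable locus is stable under generization. It is locally constructible by Lemma \ref{criterion} and (B), and therefore open.

Two models with semistable special fibers both have minimal height. So the chain joining them has at most one step, and the corresponding filtration has weight $0$. Its limit is semistable by Corollary \ref{minss}, which proves $S$-completeness. The last claim follows from Theorem \ref{main}.
\end{proof}

\begin{proposition}\label{theta}
In characteristic $0$, let $\cX$ be of finite type and $S$-complete, and let it satisfy the existence part of the valuative criterion. Then $\cX$ is $\Theta$-reductive.
\end{proposition}
\begin{proof}
A map $\Theta_R-0\to\cX$ consists of a point $\xi\in\cX(R)$ and a filtration $f:\Theta_K\to\cX$ of $x=\xi_K$. We will extend $R$ freely, and we take its residue field as our base field.

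The limit $y=f(0)$ has a model. By Proposition \ref{transplant} we can arrange that its special fiber is a closed point $c$ of $\cX$. By $S$-completeness, the group $G=\Aut(c)$ is reductive \cite[\S3]{AHH}. By \cite{AHR} there is then an affine \'etale morphism
$$\cW=[\Spec A/G]\to\cX$$
with a fixed point $w$ over $c$, inducing an isomorphism of stabilizers at $w$. The stack $\cW$ is $\Theta$-reductive, and $\cW\to\Spec A^G$ satisfies the existence part of the valuative criterion \cite[\S3 and Appendix A]{AHH}. So it suffices to lift $\xi$ and $f$ to $\cW$ with the same generic fiber.

The stacks $\Spec R$, $\Theta_K$, $\Theta_k$ and $\ST_R$ are coherently complete along their closed points \cite{AHR}, and $\bG_m$ is connected. Hence lifting a map from one of them along $\cW\to\cX$ is the same as lifting the image of the closed point.

We first lift the model of $y$ through $w$. This lifts $y$, hence $f$, and gives a lift $\tilde x\in\cW(K)$ of $x$. The lifts of $x$ and $y$ have the same image in $\Spec A^G$, and this image extends to an $R$-point through the image of $w$. So $\tilde x$ has a model $\tilde\xi'$ whose special fiber specializes to $w$. By Proposition \ref{transplant} we may assume that the special fiber is $w$.

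By $S$-completeness there is a map $\ST_R\to\cX$ joining the image of $\tilde\xi'$ to $\xi$. Its restriction to $b=0$ is a filtration of the closed point $c$, so it factors through $BG\subset\cX$. The point $w$ defines a lift $BG\to\cW$. This lifts the filtration, and therefore all of $\ST_R$. At one end the lift agrees with $\tilde\xi'$, because it does so on the special fiber. At the other end it is thus a lift of $\xi$ with generic fiber $\tilde x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli}]
By \cite[Theorem A]{AHH}, a stack of finite type with affine diagonal in characteristic $0$ has a proper good moduli space if and only if it is $S$-complete, is $\Theta$-reductive and satisfies the existence part of the valuative criterion. Now apply Propositions \ref{open} and \ref{theta}.
\end{proof}

\section{Fourth step: Torsors under parahoric group schemes}

Let $C$ be as in Theorem \ref{parahoric}, of genus $g$ and with function field $F$. A parahoric group scheme $\cG$ is a smooth affine group scheme over $C$ with connected fibers, which over each completed local ring is a parahoric group scheme in the sense of Bruhat and Tits. Let $G$ be its generic fiber. We use two known facts, valid in all characteristics.
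\begin{enumerate}
\item There is a closed embedding $\cG\subset\SL(\cV)$ with quasi-affine quotient, where $\cV$ is a vector bundle on $C$. The stack $\Bun_\cG$ is smooth and locally of finite type \cite{PR,H2}.
\item The Beilinson-Drinfeld Grassmannian $\Gr_\cG\to C$ is ind-proper \cite{Richarz}.
\end{enumerate}
The property in (1) is preserved if we add any other representation to $\cV$. So Theorem \ref{parahoric} covers all rational rays in the interior of the cone spanned by the inverse determinants of cohomology. Parabolic weights arise from sums of different $\cG$-stable lattices in one representation of $G$.

\begin{lemma}\label{limits}
Every point of $\Bun_\cG(K)$ has a model.
\end{lemma}
\begin{proof}
This is the first step of \cite{H1}. A $G$-torsor over $\oK(C)$ is trivial \cite[8.6]{BoSp}. After a finite extension, our torsor is therefore obtained from the trivial one by successive modifications at finitely many points of $C(K)=C(R)$. By (2), each of these modifications extends over $R$.
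\end{proof}

Let $n$ be the rank of $\cV$. For a torsor $E$ let $V$ be the associated vector bundle, so that $\det V=\det\cV$ and $\cL_E=\det R\Gamma(C,V)^{-1}$. For $c\geq0$ let $\cU_c\subset\Bun_\cG$ be the open substack where all subbundles of $V$ have degree $\leq c$. Below, $E$ may be defined over any algebraically closed extension of $k$, which we suppress. All constants depend only on $C$, $\cG$ and $\cV$.

Since $G$ is reductive, the ring of $G$-invariant polynomial functions of $n$ vectors in $\cV_F$ is finitely generated. Choose multihomogeneous generators $\varphi_1,\dots,\varphi_r$, including the determinant, of multidegrees $\delta_j\in\bZ^n$. They can be evaluated on vectors of $V_F$. There is a fixed divisor $D$ such that they map local sections of $V$ to $\cO(D)$.

A basis $v=(v_1,\dots,v_n)$ of $V_F$ defines a flag of subbundles $V_i\subset V$. Put $L_i=V_i/V_{i-1}$ and $\ell_i=\deg L_i$. We define a cone
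$$\sigma(v)=\{a\in\bR^n\mid a_1\leq\dots\leq a_n,\ \ \langle\delta_j,a\rangle\geq0\text{ whenever }\varphi_j(v)\neq0\}.$$
A non-decreasing $a\in\bZ^n$ lies in $\sigma(v)$ if and only if all invariants of $(t^{a_1}v_1,\dots,t^{a_n}v_n)$ are regular at $t=0$. In particular $|a|:=\sum a_i\geq0$ on $\sigma(v)$. We call $i$ a \emph{jump} of $a$ if $a_i<a_{i+1}$, and we put
$$\mu(v,a)=\sum_i a_i\ell_i=a_n\deg\cV-\sum_{i<n}(a_{i+1}-a_i)\deg V_i.$$
Only finitely many cones occur. We fix a finite set $S\subset\bZ^n$ containing a system of generators for each of them.

Let $\lambda$ be a cocharacter of $\Aut(E_F)$ defined over $F$, and let $v$ be an eigenbasis with non-decreasing weights $a$. Then $a\in\sigma(v)$ and $|a|=0$, and we put $\mu(\lambda)=\mu(v,a)$. \emph{Ramanathan's inequalities} are:
\begin{equation}\label{ramanathan}
\mu(\lambda)\geq0\quad\text{for all }\lambda:\bG_{m,F}\to\Aut(E_F).
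\end{equation}

\begin{lemma}\label{rees}
Let $a\in\sigma(v)$ be integral with $|a|=0$. Then the constant family $E$ on $C\times\bG_m$ extends to a $\cG$-torsor on $C\times\bA^1$ whose vector bundle is the Rees bundle $\sum_i t^{a_i}V_i[t]$. This degeneration has weight $\mu(v,a)$, and $\mu(v,a)=\mu(\lambda)$ for some cocharacter $\lambda$.
\end{lemma}
\begin{proof}
The quotient by $G$ of the space of bases of $\cV_F$ is affine. Its coordinate ring is generated by the $\varphi_j$ and $\det^{-1}$. So $t\mapsto(t^{a_i}v_i)$ extends to a map from $\bA^1_F$ to this quotient, and we get a $\bG_m$-equivariant $G$-torsor $\cP$ on $\bA^1_F$.

The scheme of isomorphisms $\cP_0\times\bA^1\cong\cP$ is smooth and affine over $\bA^1_F$, and has an invariant section over $0$. This section lifts equivariantly modulo all powers of $t$. Being graded, the lift is defined over $F[t]$. Thus $\cP\cong E_F\times\bA^1$, with $\bG_m$ acting through a cocharacter. In other words, the $t^{a_i}v_i$ span $\lambda(t)V_F[t]$ for some $\lambda$.

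The cocharacter $\lambda$ extends over a dense open $U\subset C$, and there it defines the desired extension. For $p\in C-U$, the map $t\mapsto\lambda(t)^{-1}$ from $\bG_m$ to the affine Grassmannian of $\Aut(E)$ at $p$ extends to $\bA^1$, by (2). Gluing gives a torsor on $C\times\bA^1$. Its vector bundle agrees with the Rees bundle outside finitely many points, hence everywhere.

Let $\cO(1)$ be the line bundle of a point of $C$. Since $\det V$ is fixed, twisting by $\cO(m)$ does not change $\cL$. For large $m$, choose a basis $s_l$ of $H^0(V(m))$ adapted to the flag, and put $b_l=a_i$ if $s_l$ belongs to $L_i$. The $t^{b_l}s_l$ form a basis of the sections of the twisted Rees bundle. So the weight is $\sum b_l=\sum a_i(\ell_i+m+1-g)=\mu(v,a)$. The same computation with an eigenbasis of $\lambda$ shows that it is $\mu(\lambda)$.
\end{proof}

The next lemma replaces the theory of the canonical reduction.

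\begin{lemma}\label{bounded}
There are constants $c_0\leq c_1$ with the following properties.
\begin{enumerate}
\item Every $E\notin\cU_{c_0}$ violates {\rm (\ref{ramanathan})}, and has a degeneration of negative weight whose limit has the same vector bundle as $E$.
\item Every $E\in\cU_{c_0}$ which violates {\rm (\ref{ramanathan})} has a degeneration of negative weight with limit in $\cU_{c_1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose a flag in $V$ such that each $L_i$ has maximal degree in $V/V_{i-1}$. By Riemann-Roch, $\ell_i\geq\ell_{i+1}-2g$. Hence $H^1(L_i^{-1}\otimes V_{i-1}(c))=0$ for a constant $c$, and the inclusion $L_i(-c)\to L_i$ lifts to $V_i$. Let $v_i$ span the generic fiber of this lift. If $\varphi_j(v)\neq0$, then $\varphi_j$ gives a non-zero map $\bigotimes_iL_i(-c)^{\delta_{j,i}}\to\cO(D)$. So $\langle\delta_j,\ell\rangle$ is bounded above. Thus $-\ell$ satisfies the conditions defining $\sigma(v)\cap\{|a|=0\}$ up to a bounded error.

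Suppose that no $c_0$ works. Then there is a sequence of counterexamples with $\|\ell\|\to\infty$. Passing to a subsequence, we may assume that $\sigma=\sigma(v)$ is constant and that $-\ell/\|\ell\|$ converges to some $a^\infty\in\sigma\cap\{|a|=0\}$. In the smallest face of this rational cone containing $a^\infty$, choose an integral $a$ with $\langle a,a^\infty\rangle>0$.

Far out in the sequence we have $\mu(v,a)<0$. Every jump $i$ of $a$ is a jump of $a^\infty$, so $\ell_i-\ell_{i+1}\to\infty$. Hence $\mathrm{Ext}^1(V/V_i,V_i)$ eventually vanishes for all jumps, and the special fiber of the Rees bundle is isomorphic to $V$. By Lemma \ref{rees} these torsors are not counterexamples.

(2) We have $\mu(v,a)<0$ for some $a\in\sigma(v)$ with $|a|=0$. Since $|a|=0$ defines a face of $\sigma(v)$, we may take $a\in S$. All $\deg V_i$ are at most $c_0$, so the second formula for $\mu$ bounds $\deg V_i$ from below at the jumps. The subbundles of the associated graded bundle then have degree bounded above. Now apply Lemma \ref{rees}.
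\end{proof}

Next we embed bounded parts of $\Bun_\cG$ into quotients of affine schemes. Let $\cB_m\subset\Bun_\cG$ be the open substack where $V(m)$ is globally generated and $H^1(V(m))=0$. Each $\cU_c$ is contained in $\cB_m$ for all large $m$. Put $N=\chi(\cV(m))$, and let $\cR$ be the $\cO_C$-algebra of $\cG$-invariant functions on the total space of $\cV(m)^N$.

Let $T$ be the quotient by $\cG$ of the open set of $N$-tuples which span $\cV(m)$. It is covered by the loci where some $n\times n$ minor does not vanish. The minors are invariant, and these loci are quasi-affine over $C$ by our choice of $\cV$. Hence $T\to\Spec\cR$ is an open immersion. As $T$ is of finite type, it is also open in $\Spec\cR'$ for any sufficiently large finitely generated subalgebra $\cR'\subset\cR$. We choose $\cR'$ to be $\GL_N$-stable, with the same generic fiber as $\cR$.

The sections of $\Spec\cR'\to C$ form an affine scheme $Z$ of finite type with an action of $\GL_N$. A section of $T$ is a torsor $E$ together with $N$ sections generating $V(m)$. So
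$$\cB_m=[Z_1/\GL_N],$$
where $Z_1\subset Z$ is the open subscheme on which, in addition, $H^1(V(m))=0$ and these sections form a basis. In particular the $\cU_c$ are quasi-compact. Functions on $Z$ which transform by $\det^j$ give sections of $\cL^j$ on $\cB_m$.

Let $Z^{ss}$ be the locus where some such function with $j>0$ does not vanish. We use the numerical criterion in King's form \cite[\S2]{King}. A point $z$ lies in $Z^{ss}$ if and only if every cocharacter of $\GL_N$ for which $z$ has a limit in $Z$ has weights $b_1,\dots,b_N$ with $\sum b_l\geq0$. In this case, the closed orbit in the closure of the orbit of $z$ in $Z^{ss}$ is reached by such a cocharacter with $\sum b_l=0$.

\begin{proposition}\label{git}
The following holds for all large $m$. Let $E$ satisfy {\rm (\ref{ramanathan})} and let $z\in Z_1$ lie over $E$. Then $z\in Z^{ss}$ and $E$ is semistable. Moreover, every limit of $z$ under a cocharacter with $\sum b_l=0$ is a point of $Z_1$ lying over a semistable torsor.
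\end{proposition}
\begin{proof}
By Lemma \ref{bounded} we have $E\in\cU_{c_0}$. Consider a cocharacter for which $z$ has a limit. It is given by a basis $s_1,\dots,s_N$ of $H^0(V(m))$ and weights $b_1\leq\dots\leq b_N$. Let $v_i$ be the first $s_l$ which is not in the $F$-span of $v_1,\dots,v_{i-1}$, and let $a_i$ be its weight. The limit exists at the generic point of $C$, so $a\in\sigma(v)$.

Put $h_i=h^0(V_i(m))$. The $s_l$ with $b_l<a_{i+1}$ are sections of $V_i(m)$, so there are at most $h_i$ of them. Therefore
\begin{equation}\label{estimate}
\sum_l b_l\ \geq\ a_1N+\sum_{i<n}(a_{i+1}-a_i)(N-h_i)=:w(a).
\end{equation}
Writing $h_i=i(m+1-g)+d_i$, we get
$$w(a)=(m+1-g)|a|+a_n\deg\cV-\sum_{i<n}(a_{i+1}-a_i)d_i.$$

A subsheaf of $V(m)$ of rank $j$ has at most $j(m+c_0+1)$ independent sections. So $d_i\leq c$ for a constant $c$. If $H^1(V_i(m))=0$, then $d_i=\deg V_i$. Otherwise $V_i(m)$ has a non-zero map to the canonical bundle, with kernel of rank $i-1$. In that case $d_i\leq c-m$, after enlarging $c$.

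Now let $a'\in S\cap\sigma(v)$. If $|a'|>0$, or if $H^1(V_i(m))\neq0$ at a jump of $a'$, then $w(a')>0$ as soon as $m$ exceeds a constant. In the remaining case $w(a')=\mu(v,a')$, which is $\geq0$ by Lemma \ref{rees}. Since $w$ is linear, we get $w(a)\geq0$, so $z\in Z^{ss}$.

For every large $m$ we have thus found a section of a power of $\cL$ on $\cB_m$ which does not vanish at $E$. Any given degeneration of $E$ lies in $\cB_m$ for large $m$. Hence $E$ is semistable.

Finally assume $\sum b_l=0$. Then $a$ is a non-negative combination of generators $a'$ with $w(a')=0$. So $|a|=0$, $\mu(v,a)=0$, and $H^1(V_i(m))=0$ at all jumps of $a$. Equality in (\ref{estimate}) shows that each $b_l$ is one of the $a_i$, and that at each jump the $s_l$ with $b_l\leq a_i$ form a basis of $H^0(V_i(m))$. So the $t^{b_l}s_l$ form a basis of the sections of the twisted Rees bundle.

The degeneration of Lemma \ref{rees} has weight $0$, so its limit $E_0$ is semistable by Corollary \ref{minss}. In particular $E_0\in\cU_{c_0}\subset\cB_m$. We obtain a map $\bA^1\to Z_1$ extending the orbit of $z$, whose value at $0$ lies over $E_0$.
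\end{proof}

\section{Conclusion}

We can now prove Theorem \ref{parahoric}. By Lemma \ref{rees} and Proposition \ref{git}, semistability is equivalent to (\ref{ramanathan}). By Lemma \ref{bounded}, the substacks $\cU_c$ with $c\geq c_1$ then verify condition (B).

Choose $m$ as in Proposition \ref{git}, with $\cU_{c_1}\subset\cB_m$. By Lemma \ref{bounded}(2), all sections of positive powers of $\cL$ on $\cB_m$ vanish at the unstable points of $\cU_{c_0}$. So the semistable torsors correspond to the open subset $Z_2\subset Z^{ss}\cap Z_1$ lying over $\cU_{c_0}$. By Proposition \ref{git}, this subset contains with each point the closed orbit in the closure of its orbit. Hence $Z_2$ is the preimage of an open subset $M$ of the quotient $Z^{ss}/\!/\GL_N$. It follows that $M$ is an adequate moduli space for $\Bun_\cG^{ss}$ in the sense of \cite{Alper}, that $M$ is quasi-projective, and that a power of $\cL$ descends to an ample line bundle on $M$.

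By Lemma \ref{limits} and Theorem \ref{main}, every semistable torsor over $K$ has a model with semistable special fiber. So $M$ is proper, and therefore projective. The ring $k\oplus\bigoplus_{j>0}H^0(\Bun^{ss}_\cG,\cL^j)$ is then finitely generated, with $\Proj$ equal to $M$.

It remains to compare sections of $\cL^j$ on $\Bun^{ss}_\cG$ and on the smooth stack $\Bun_\cG$, for $j>0$. On a connected component without semistable points, all sections vanish. On the other components the semistable locus is dense. Let $\xi$ be any model of a semistable point, and let $\xi'$ be one with semistable special fiber. For large $m$ both lie in $\cB_m$, and some section of a power of $\cL$ on $\cB_m$ is a unit along $\xi'$. This shows $h(\xi')\leq h(\xi)$. A section over $\Bun^{ss}_\cG$ is regular along $\xi'$, hence also along $\xi$. So it has no poles and extends uniquely to $\Bun_\cG$. This completes the proof.

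\end{document}
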